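\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{A strong limit theorem for Toeplitz minors and skew Young tableaux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain the complete asymptotic expansion of the Toeplitz minors generated by $e^{z}$ when both indexing partitions grow with the dimension and enclose a polygon without collinear sides. This gives a Stirling formula, with explicit power and constant, for the number of standard Young tableaux of any such skew shape.
\end{abstract}

\maketitle

\section{Introduction}

Given a function $h(z)=\sum_{k}h_{k}z^{k}$ on the unit circle and two partitions $\lambda,\mu$ with at most $L$ parts, consider the Toeplitz minor
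\begin{equation*}
D_{L}^{\mu,\lambda}(h)=\det\left(h_{j-\mu_{j}-k+\lambda_{k}}\right)_{j,k=1}^{L}.
\end{equation*}
For empty partitions and regular $h$, the strong Szeg\H{o} theorem gives its behaviour as $L\to\infty$, constant factor included. Bump and Diaconis \cite{BD} and Tracy and Widom \cite{TW} reached the same precision for fixed $\lambda$ and $\mu$; see \cite{Koz,Pet} for related results. Garc\'{\i}a-Garc\'{\i}a and Tierz \cite{GT} wrote the limit in terms of skew Schur polynomials. They also used Toeplitz minors to evaluate specializations of these polynomials for some shapes close to a rectangle.

Much less is known when both partitions grow like $L$. The basic case is $h(z)=e^{z}$. The minor is then the exponential specialization of the skew Schur function $s_{\lambda/\mu}$, and Aitken's formula reads
\begin{equation}\label{aitken}
D_{L}^{\mu,\lambda}(e^{z})=\frac{f^{\lambda/\mu}}{n!}.
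\end{equation}
Here $n$ is the number of cells of $\lambda/\mu$ and $f^{\lambda/\mu}$ is its number of standard Young tableaux. The asymptotics of these numbers are surveyed in \cite{Pak}. Precise results exist when $\mu$ is small \cite{Sta,DF}, and for special families such as those with product formulas \cite{KimOh,MPP}. For general large shapes, the variational principle of Morales, Pak and Tassy \cite{MPT}, Sun \cite{Sun} and Gordenko \cite{Gor} determines $f^{\lambda/\mu}$ up to a factor $e^{o(n)}$. For the related problem of lozenge tilings, Eynard \cite{Eyn} predicted an expansion governed by topological recursion. Borot, Gorin and Guionnet \cite{BGG} obtained expansions for domains that reduce to a single discrete log-gas.

We prove an analogue of the strong Szeg\H{o} theorem in this regime. Take any connected skew shape with $n$ cells and $2d$ corners, no two sides of which lie on the same line. We show that the number of standard tableaux of its dilation by $k$ is
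\begin{equation*}
(k^{2}n)!\;k^{-k^{2}n}\;e^{k^{2}F_{0}}\;k^{-(d-1)/12}\;e^{F_{1}}\left(1+O(k^{-2})\right).
\end{equation*}
The constants $F_{0}$ and $F_{1}$ are given in closed form, and all further terms are identified.

The proof rests on a quadratic identity between Toeplitz minors. When the minors are positive, this identity is an elliptic difference equation on the lattice of shapes, and it can be studied with a random walk. Section \ref{s.prel} fixes notation and quotes two theorems. Section \ref{s.res} states the result. Section \ref{s.id} derives the identities and solves their limiting form, and section \ref{s.proof} contains the asymptotic analysis.

\section{Preliminaries}\label{s.prel}

\subsection{Skew shapes}

By a \emph{polygon} we mean the region between two paths that have the same two ends and do not otherwise meet, each made of finitely many segments going right or up. The lower path is called \emph{outer} and the upper one \emph{inner}. Polygons with integer vertices are the connected skew diagrams.

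Number the $2d$ corners counterclockwise, modulo $2d$, with $1$ at the southwest end. The even corners are then the convex corners other than the two ends. Say that $d_{+}$ of them are outer and $d_{-}$ are inner, so that $d=d_{+}+d_{-}$. The letter $r$ always denotes an even corner, and $s$ an odd one.

Let $u_{i}$ be the sum of the two coordinates of the $i$-th corner, and put $\eps_{i}=(-1)^{i}$. The sides have lengths $|u_{i+1}-u_{i}|$, we have $\sum\eps_{i}u_{i}=0$, and the area is
\begin{equation*}
Q(u)=-\tfrac12\sum\nolimits_{i}\eps_{i}u_{i}^{2}.
\end{equation*}
For fixed $d_{\pm}$ we identify a polygon, up to translation, with the point $u$ of $\Lambda\otimes\mathbb{R}$, where
\begin{equation*}
\Lambda=\left\{u\in\mathbb{Z}^{2d}:\ \textstyle\sum\eps_{i}u_{i}=0\right\}/\,\mathbb{Z}\mathbf{1},\qquad\mathbf{1}=(1,\dots,1).
\end{equation*}
Let $e_{i}$ be $\eps_{i}$ times the $i$-th coordinate vector. The elements of $\Lambda$ are the sums $\sum n_{i}e_{i}$ with $\sum n_{i}=0$. Put $v_{rs}=e_{r}-e_{s}$, and note that
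\begin{equation}\label{area}
Q(v_{rs})=0,\qquad Q(u\pm v_{rs})=Q(u)\pm(u_{s}-u_{r}).
\end{equation}
If a set of pairs $rs$ forms a connected graph on the corners, the corresponding vectors $v_{rs}$ generate $\Lambda$.

A polygon is \emph{generic} if no two of its sides lie on the same line. This excludes finitely many hyperplanes. The sides of a generic polygon lie on $d$ horizontal and $d$ vertical lines, and we call the $2d-2$ distances between consecutive parallel lines its \emph{gaps}. The polygons whose lines come in a given order form a \emph{chamber}. This is an open simplicial cone, with the gaps as linear coordinates. We write $N=N(u)$ for half the perimeter, and $\delta=\delta(u)$ for the smallest gap divided by $N$.

For an integer polygon, let $A$ be the set of coordinate sums of the lower ends of the vertical unit steps of the outer path. Define $B$ likewise for the inner path. The minor \eqref{aitken} is
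\begin{equation}\label{tau}
\tau(u)=\det\left(\frac{1}{(\alpha-\beta)!}\right)_{\alpha\in A,\ \beta\in B}>0.
\end{equation}

\subsection{Differentials on a rational curve}\label{s.tr}

Let $X$ and $Y$ be rational functions of $t$. Assume that the poles and the critical points $c$ of $X$ are simple, and that $Y$ is regular with $dY\neq0$ at each $c$. Let $\sigma$ be the local involution at $c$ that preserves $X$. Topological recursion starts from $\omega_{0,1}=Y\,dX$ and $\omega_{0,2}=dt\,dt'/(t-t')^{2}$, and defines
\begin{multline*}
\omega_{g,n+1}(t_{0},I)=\sum_{c}\Res_{t=c}\frac{\frac12\int_{\sigma t}^{t}\omega_{0,2}(t_{0},\cdot)}{\omega_{0,1}(t)-\omega_{0,1}(\sigma t)}\\
\times\Big(\omega_{g-1,n+2}(t,\sigma t,I)+\sum\omega_{g_{1},|I_{1}|+1}(t,I_{1})\,\omega_{g_{2},|I_{2}|+1}(\sigma t,I_{2})\Big).
\end{multline*}
The last sum runs over $g_{1}+g_{2}=g$ and $I_{1}\sqcup I_{2}=I$, omitting the terms that contain $\omega_{0,1}$.

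\begin{theorem*}[Eynard, Orantin \cite{EO}]
For $2g-2+n>0$ the forms $\omega_{g,n}$ are symmetric and rational. Their poles lie at the critical points and have no residues. Multiplying $\omega_{0,1}$ by $k$ multiplies $\omega_{g,n}$ by $k^{2-2g-n}$.

Suppose that along a family of pairs $(X,Y)$ the derivative of $\omega_{0,1}$ at fixed $X$ is $\mathcal{S}\omega_{0,2}$. Here $\mathcal{S}$ is a linear combination of path integrals and evaluations, away from the critical points, acting on one variable. Then the derivative of $\omega_{g,n}$ at fixed $X$ is $\mathcal{S}\omega_{g,n+1}$.
\end{theorem*}

Let $a=\sum n_{i}[t_{i}]$ be a divisor of degree zero avoiding the critical points. We write $\int_{a}=\sum n_{i}\int^{t_{i}}$, and $\int_{a}^{n}$ for this operation applied to $n$ variables. Consider the formal series, graded by $2g-2+n$,
\begin{equation*}
\Theta(a)=\exp\sum_{n\geq1,\ 2g-2+n>0}\frac{1}{n!}\int_{a}^{n}\omega_{g,n},\qquad K(p,q)=\frac{\Theta([p]-[q])}{p-q}.
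\end{equation*}

\begin{theorem*}[Alexandrov, Bychkov, Dunin-Barkowski, Kazarian, Shadrin \cite{ABDKS}]
The forms $\omega_{g,n}$ of a rational curve are KP integrable. Thus they satisfy Fay's identity
\begin{equation}\label{fay}
K(p,q)K(p',q')-K(p,q')K(p',q)=\frac{(p-p')(q'-q)\,\Theta([p]+[p']-[q]-[q'])}{(p-q)(p-q')(p'-q)(p'-q')}.
\end{equation}
\end{theorem*}

\section{Toeplitz minors indexed by large skew shapes}\label{s.res}

Fix $d_{\pm}$. By a \emph{curve} we mean a real rational function
\begin{equation*}
z(t)=z(\infty)+\sum_{r}\frac{w_{r}}{t_{r}-t},\qquad w_{r}>0,
\end{equation*}
whose $d$ zeros $t_{s}$ and $d$ poles $t_{r}$, which interlace, are labelled $t_{1},\dots,t_{2d}$ in increasing cyclic order. Curves related by a change of $t$ in $PSL_{2}(\mathbb{R})$ are identified. In the formulas below we take all the $t_{i}$ finite. Put
\begin{equation*}
w_{s}=\frac{1}{z'(t_{s})},\qquad x(t)=\sum_{r\ \mathrm{inner}}\frac{w_{r}}{t_{r}-t},\qquad y(t)=x(t)-z(t).
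\end{equation*}
The \emph{polygon of the curve} is given by
\begin{equation*}
u_{i}=x(t_{i})\ \text{ on the outer path},\qquad u_{i}=y(t_{i})\ \text{ on the inner path}.
\end{equation*}
This is a polygon because $x$ increases, $y$ decreases, $x=y$ at the points $t_{s}$, and the numbers $\eps_{i}u_{i}$ are the residues of $-x\,dz/z$. Adding a common constant to $x$ and $y$ only translates it.

We apply section \ref{s.tr} with $X=z$ and $Y=-x/z$, and identify the vector $\sum n_{i}e_{i}$ with the divisor $\sum n_{i}[t_{i}]$. Define
\begin{align*}
F_{0}&=\sum_{i<j}\eps_{i}\eps_{j}u_{i}u_{j}\log\frac{|t_{i}-t_{j}|}{\sqrt{w_{i}w_{j}}}+\frac32Q(u),\\
F_{1}&=(d-1)\zeta'(-1)-\frac{1}{24}\log J,\qquad J=\frac{\prod_{i}w_{i}}{(\sum_{i}\eps_{i}t_{i})^{2}}\prod_{z'(c)=0}x'(c),\\
F_{g}&=\frac{1}{2-2g}\int_{u}\omega_{g,1}\qquad(g\geq2).
\end{align*}
Here $\zeta$ is the Riemann zeta function. The $2d-2$ critical points $c$ come in conjugate pairs and are counted with multiplicity. These quantities do not depend on the coordinate $t$, as one checks for affine maps and for $t\mapsto-1/t$.

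\begin{theorem}\label{main}
Every generic polygon is the polygon of exactly one curve. The functions $F_{g}$, extended by continuity where $z$ has multiple critical points, are real analytic on each chamber. For fixed $d$, $\delta_{0}>0$ and $M\geq1$,
\begin{equation*}
\log\tau(u)=\sum_{g=0}^{M}F_{g}(u)+O\left(N^{-2M}\right)\qquad(N\to\infty),
\end{equation*}
uniformly over the generic integer polygons with $2d$ corners and $\delta(u)\geq\delta_{0}$.
\end{theorem}

Multiplying $z$ by $k$ multiplies $u$ by $k$ and $w_{i}$ by $k^{\eps_{i}}$. Hence
\begin{equation*}
F_{0}(ku)=k^{2}F_{0}(u)-k^{2}Q(u)\log k,\qquad J(ku)=k^{2d-2}J(u),
\end{equation*}
and $F_{g}(ku)=k^{2-2g}F_{g}(u)$ for $g\geq2$. This gives the formula of the introduction.

\begin{corollary}
Let $u$ be a generic skew shape with $n$ cells and $2d$ corners. As $k\to\infty$, the number of standard Young tableaux of shape $ku$ is
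\begin{equation*}
\frac{(k^{2}n)!}{k^{k^{2}n}}\;\frac{e^{k^{2}F_{0}+(d-1)\zeta'(-1)}}{k^{(d-1)/12}\,J^{1/24}}\;\exp\left(\sum_{g=2}^{M}\frac{F_{g}}{k^{2g-2}}+O(k^{-2M})\right),
\end{equation*}
with $J$ and the $F_{g}$ evaluated at $u$.
\end{corollary}

We give two examples that can be compared with exact formulas. In both, one of the $t_{i}$ is at infinity and should be moved before evaluating. The $\alpha\times\beta$ rectangle has $x=\beta-\alpha-\alpha\beta/t$ and $y=-t$, which gives
\begin{equation}\label{rect}
F_{0}=\frac{\alpha^{2}\log\alpha+\beta^{2}\log\beta-(\alpha+\beta)^{2}\log(\alpha+\beta)+3\alpha\beta}{2},\qquad J=\Big(\frac{\alpha\beta}{\alpha+\beta}\Big)^{2}.
\end{equation}
The shape $(3,3,2)/(1)$ has $x(t)=3(b^{2}-1)t/(b^{2}-t^{2})$ and $y(t)=x(1/t)$, where $b=(3+\sqrt5)/2$. This gives $e^{F_{0}}=e^{21/2}\,5^{25/2}\,2^{-22}\,3^{-18}$ and $J=(5/24)^{2}$, in agreement with the product formula for its dilations \cite{KimOh,MPP}. Already for $k=1$ the leading factor is about $42.7$, and the exact number is $42$.

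Polygons with collinear sides, and symbols other than $e^{z}$, are not treated here.

\section{Quadratic identities between Toeplitz minors}\label{s.id}

\subsection{Exact identities}

Set
\begin{equation*}
p_{rs}(u)=\frac{\tau(u+v_{rs})\,\tau(u-v_{rs})}{\tau(u)^{2}}.
\end{equation*}
The first two identities below hold for any symbol. The second belongs to the family of relations between Schur functions studied by Kleber and Fulmek \cite{Kle,FK}.

\begin{proposition}\label{p.id}
Let $u$ be an integer polygon whose sides have length at least $10$.

\emph{(a)} Let $i,j,k,l$ be corners in cyclic order, and let $u^{\circ}$ be $u$ minus two of $e_{i},e_{j},e_{k},e_{l}$. Writing $[ij]=\tau(u^{\circ}+e_{i}+e_{j})$, we have
\begin{equation}\label{P}
[ik][jl]=[ij][kl]+[il][jk].
\end{equation}

\emph{(b)} For all $r$ and $s$,
\begin{equation}\label{E}
\sum\nolimits_{s'}p_{rs'}=\sum\nolimits_{r'}p_{r's}=1.
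\end{equation}

\emph{(c)} For all $r$,
\begin{equation}\label{M}
\sum\nolimits_{s}p_{rs}u_{s}=u_{r}.
\end{equation}

\emph{(d)} Let $j=i+1$, and let $r$ run over the even corners of the path that does not contain the side $ij$. Then
\begin{equation}\label{S}
|u_{j}-u_{i}|\,\tau(u)\,\tau(u+e_{i}-e_{j})=\sum\nolimits_{r}\tau(u+e_{i}-e_{r})\,\tau(u+e_{r}-e_{j}).
\end{equation}

If the vertical side at one corner $r$ is allowed any positive integer length, then \eqref{E} still holds, and so does \eqref{M} for that corner.
\end{proposition}

\begin{proof}
Take a large interval $I\subset\mathbb{Z}$, and order $I\sqcup I$ with the first copy increasing and the second decreasing. Append to the Toeplitz matrix an antidiagonal matrix of alternating signs. Up to a global sign, \eqref{tau} becomes the maximal minor $[S(u)]$ indexed by $S(u)=A\sqcup(I\setminus B)$. For sets $S^{-}$ and $S^{+}$ with one element fewer and one more than $S(u)$, the Pl\"ucker relation is
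\begin{equation}\label{pl}
\sum_{\alpha\in S^{+}\setminus S^{-}}\pm\,[S^{-}\cup\alpha]\,[S^{+}\setminus\alpha]=0.
\end{equation}
The sign is the parity of the position of $\alpha$ in the symmetric difference $S^{-}\triangle S^{+}$.

Adding $e_{i}$ to $u$ removes an element $i^{+}$ from $S(u)$. Subtracting $e_{i}$ inserts an adjacent element $i^{-}$. These pairs occur in the order $i=2,3,\dots,2d,1$. So \eqref{P} is the three-term Pl\"ucker relation.

Now take $S^{-}=S(u+e_{r})$ and $S^{+}=S(u+\mathbf{1}-e_{r})$. Since $\mathbf{1}=\sum\eps_{i}e_{i}$, the symmetric difference has exactly one element at each corner, and $S^{+}\setminus S^{-}$ consists of $r^{+}$ and all the $s^{-}$. Thus \eqref{pl} reads
\begin{equation*}
\tau(u)\tau(u+\mathbf{1})=\sum\nolimits_{s}\tau(u+v_{rs})\tau(u+\mathbf{1}-v_{rs}).
\end{equation*}
A Toeplitz minor is invariant under translation by $\mathbf{1}$, so the first sum in \eqref{E} is $1$. The sets $S(u+\mathbf{1}+e_{s})$ and $S(u-e_{s})$ give the second sum.

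Let $\tau_{r}(u)$ be the minor of the shape with the cell at the corner $r$ removed. It is obtained by replacing $r^{+}$ with $r^{-}$ in $S(u)$. Removing the largest or the smallest entry of a tableau shows that
\begin{equation}\label{branch}
Q(u)\tau(u)=\sum_{r\ \mathrm{outer}}\tau_{r}(u)=\sum_{r\ \mathrm{inner}}\tau_{r}(u).
\end{equation}
Make this replacement in $S^{-}=S(u+e_{r})$ at a corner $r'\neq r$. The pattern of the symmetric difference is unchanged, so $\tau_{r'}(u)\tau(u)=\sum_{s}\tau_{r'}(u+v_{rs})\tau(u-v_{rs})$. Summing over the corners $r'$ of the path opposite to $r$ gives $Q(u)=\sum_{s}p_{rs}Q(u+v_{rs})$. By \eqref{area} this is \eqref{M}. The arguments for \eqref{E} and \eqref{M} are not affected by a short vertical side at $r$.

Finally, let $a=e_{i}-e_{j}$. The three-term relation for the elements $i^{+},j^{-},r^{+},r^{-}$ is
\begin{equation*}
\tau(u)\tau_{r}(u+a)-\tau_{r}(u)\tau(u+a)=\pm\,\tau(u+e_{i}-e_{r})\,\tau(u+e_{r}-e_{j}).
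\end{equation*}
The sign depends only on the cyclic order of the four elements, which is the same for all $r$ in (d). Summing over $r$ and using \eqref{branch} and \eqref{area} gives \eqref{S}.
\end{proof}

The next lemma turns genericity into ellipticity. From now on, $C$ denotes positive constants that depend only on $d$ and other fixed data.

\begin{lemma}\label{l.ell}
Let $u$ be generic, with sides of length at least $10$. There is $\theta\geq C^{-1}\delta^{C}$ such that the pairs $rs$ with $p_{rs}(u)\geq\theta$ form a connected graph on the corners.
\end{lemma}

\begin{proof}
Place the corners on a circle. If the chords $rs$ and $r's'$ cross, then \eqref{P} gives $\tau(u\pm v_{rs'})\tau(u\pm v_{r's})\geq\tau(u\pm v_{rs})\tau(u\pm v_{r's'})$. Therefore
\begin{equation*}
p_{rs'}\geq p_{rs'}p_{r's}\geq p_{rs}p_{r's'}.
\end{equation*}
Start from the threshold $\delta/(2d^{2})$ and square it repeatedly. Within $2d$ steps we reach a $\theta$ such that the graphs for $\theta$ and $\theta^{2}$ have the same components. By the inequality, edges of different components do not cross. So if there is more than one component, one of them is a proper cyclic interval $I$.

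Summing \eqref{E} over $I$ shows that its numbers of even and odd corners differ by at most $d^{2}\theta<1$, so they are equal. Then $|\sum_{i\in I}\eps_{i}u_{i}|$ is the distance between the lines of the two parallel sides that enter and leave $I$. It is thus at least $\delta N$. On the other hand, translate so that $0\leq u_{i}\leq N$. By \eqref{E} and \eqref{M},
\begin{equation*}
\Big|\sum_{i\in I}\eps_{i}u_{i}\Big|=\Big|\sum_{r\in I,\,s\notin I}p_{rs}u_{s}-\sum_{r\notin I,\,s\in I}p_{rs}u_{s}\Big|\leq d^{2}\theta N<\delta N,
\end{equation*}
a contradiction.
\end{proof}

\subsection{The limiting equations}

For a quadratic form $H$ on $\Lambda\otimes\mathbb{R}$ put $\kappa_{ij}=e^{-H(e_{i}-e_{j})/2}$, so that
\begin{equation}\label{Hk}
H\Big(\sum n_{i}e_{i}\Big)=\sum_{i\neq j}n_{i}n_{j}\log\kappa_{ij}.
\end{equation}
If $\log\tau$ were a quadratic polynomial with Hessian $H$ near $u$, then \eqref{P} and \eqref{S} would become
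\begin{align}
\kappa_{ik}\kappa_{jl}&=\kappa_{ij}\kappa_{kl}+\kappa_{il}\kappa_{jk},\label{P0}\\
|u_{i+1}-u_{i}|&=\sum\nolimits_{r}\frac{\kappa_{i,i+1}}{\kappa_{ir}\kappa_{i+1,r}}.\label{S0}
\end{align}
The first equation is the Ptolemy relation for Penner's lambda lengths \cite{Pen}. The solutions of the system are the curves of section \ref{s.res}, which play the role of the rational curves in the theory of limit shapes \cite{KO,KP}.

\begin{lemma}\label{l.curve}
\emph{(a)} The formula $\kappa_{ij}=|t_{i}-t_{j}|/\sqrt{w_{i}w_{j}}$ identifies the curves with the manifold $\mathcal{M}$ of forms $H$ satisfying \eqref{P0}. The polygon of the curve is given by \eqref{S0}.

\emph{(b)} If $H$ satisfies \eqref{P0} up to factors $1+O(\eta)$, with $\eta$ small, then $H$ is at distance $O(\eta)$ from $\mathcal{M}$, uniformly in $H$.

\emph{(c)} The map from curves to polygons is an injective local diffeomorphism.
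\end{lemma}

\begin{proof}
The positive solutions of \eqref{P0} are the $2\times2$ minors of $2d$ vectors in the plane, unique up to $SL_{2}(\mathbb{R})$. So they have the stated form, with arbitrary weights $w_{i}>0$. The expression \eqref{Hk} is well defined modulo $\mathbf{1}$ if and only if $\sum_{j\neq i}\eps_{j}\log\kappa_{ij}$ is independent of $i$. Equivalently,
\begin{equation}\label{weights}
w_{i}^{\eps_{i}}\prod\nolimits_{j\neq i}|t_{i}-t_{j}|^{\eps_{j}}\quad\text{is independent of }i.
\end{equation}
This says that the $w_{i}$ are the weights of a curve $z=\mathrm{const}\cdot\prod(t-t_{j})^{-\eps_{j}}$. Equation \eqref{S0} is then the increment of $x$, or of $-y$, between $t_{i}$ and $t_{i+1}$. This proves (a).

For (b), take the exact solution of \eqref{P0} with the same values of $\kappa_{1j}$ and $\kappa_{j,j+1}$. The other values are computed from these without subtractions, so they change by factors $1+O(\eta)$. Changing the $w_{i}$ by such factors restores \eqref{weights}.

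For (c), we first show that $t\mapsto(x,y)$ is an immersion of the Riemann sphere. This is clear at real points. Choose $t$ so that the inner poles are negative and the outer ones positive, and let $\operatorname{Im}t>0$. If $\operatorname{Re}t\geq0$, every term $w_{r}/(t-t_{r})^{2}$ of $x'(t)$ has negative imaginary part, so $x'(t)\neq0$. If $\operatorname{Re}t\leq0$, then $y'(t)\neq0$ in the same way. In particular $x'(c)=y'(c)\neq0$ at the critical points of $z$, and $J>0$.

Along a family of curves, the derivative of $\omega_{0,1}=-x\,dz/z$ at fixed $z$ is $(\dot{x}\,dy-\dot{y}\,dx)/z$. It is regular away from the $t_{i}$. Near $t_{i}$, either $x$ or $x-z$ equals $u_{i}+O(z^{-\eps_{i}})$. Hence
\begin{equation}\label{var}
\frac{\dot{x}\,dy-\dot{y}\,dx}{z}=\sum_{i}\frac{\eps_{i}\dot{u}_{i}\,dt}{t-t_{i}}=\int_{\dot{u}}\omega_{0,2}.
\end{equation}
Suppose the polygon is stationary. After adding a constant to $x$ and $y$ we have $\dot{u}=0$, so $(\dot{x},\dot{y})$ is the image of a vector field on the sphere. This field is holomorphic because the map is an immersion, so the variation is a change of coordinate. Both spaces have dimension $2d-2$, and the map is thus a local diffeomorphism.

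Finally, let $(x,y)$ and $(\tilde{x},\tilde{y})$ give the same numbers $u_{i}$. The equations $x(t)=\tilde{x}(\tilde{t})$ and $y(t)=\tilde{y}(\tilde{t})$ have bidegrees $(d_{-},d_{-})$ and $(d_{+},d_{+})$. They have at most $2d_{+}d_{-}$ common solutions in $\mathbb{P}^{1}\times\mathbb{P}^{1}$, or else infinitely many. The $2d$ pairs $(t_{i},\tilde{t}_{i})$ are solutions.

Between consecutive outer poles, $x$ is bounded and $y$ runs over all of $\mathbb{R}$. Between consecutive inner poles, $\tilde{y}$ is bounded and $\tilde{x}$ runs over all of $\mathbb{R}$. Two such arcs in the plane must cross. Exchanging also the roles of the two curves, we find in total
\begin{equation*}
2d+2(d_{+}-1)(d_{-}-1)=2d_{+}d_{-}+2
\end{equation*}
distinct solutions. So the two maps have the same image. Both are birational onto it, since they are immersions and the point $(u_{2},\infty)$ has a single preimage. They therefore differ by a M\"obius map. This map carries $z$ to $\tilde{z}$, so it preserves the upper half-plane, and it sends $t_{2}$ to $\tilde{t}_{2}$. The curves are the same.
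\end{proof}

\section{The asymptotic expansion}\label{s.proof}

We now prove theorem \ref{main}, working in a fixed chamber. Write $\varphi=\log\tau$ and
\begin{equation*}
\nabla_{a}\varphi(u)=\varphi(u+a)-\varphi(u),\qquad\Delta_{a}=\nabla_{a}+\nabla_{-a}\qquad(a\in\Lambda).
\end{equation*}
The letter $v$ runs over the vectors $v_{rs}$, indexed by the pairs $rs$. Thus $p_{v}=e^{\Delta_{v}\varphi}$, and \eqref{E} gives
\begin{equation}\label{EE}
\sum\nolimits_{v}e^{\Delta_{v}\varphi}=d.
\end{equation}
Let $\mathcal{V}$ consist of the vectors $v$, a basis of $\Lambda$, and the sums of two basis vectors. We use two elementary facts about a function $R$ on $\Lambda$. In both, the hypotheses are needed on a bounded neighbourhood of the point considered.

\begin{itemize}
\item[(i)] Bounds on $|\Delta_{a}R|$ for $a\in\mathcal{V}$ give bounds of the same order on all second differences. Indeed, $(\Delta_{a+b}-\Delta_{a}-\Delta_{b})R(u)$ is the sum of the values of $\nabla_{a}\nabla_{b}R$ at $u$ and at $u-a-b$. Their difference is a value of $\nabla_{b}\Delta_{a}R$ plus a value of $\nabla_{a}\Delta_{b}R$.
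\item[(ii)] Lower bounds on every $\Delta_{a}R$, together with upper bounds on the $\Delta_{v}R$, give upper bounds of the same order on every $\Delta_{a}R$. This follows by induction from
\begin{equation*}
(\Delta_{a+v}+\Delta_{a-v})R(u)=\Delta_{v}R(u+a)+\Delta_{v}R(u-a)+2\Delta_{a}R(u).
\end{equation*}
\end{itemize}

\subsection{A random walk on skew shapes}

Let $U_{n}$ be the Markov chain that jumps from $u$ to each of $u\pm v$ with probability $p_{v}(u)/2d$. It is a martingale with bounded steps. Equation \eqref{EE} at $u+a$ says that $\sum_{v}p_{v}(u)\exp(\Delta_{v}\nabla_{a}\varphi(u))=d$. By Jensen's inequality,
\begin{equation*}
\nabla_{a}\varphi(U_{n})\ \text{ and }\ \Delta_{a}\varphi(U_{n})\ \text{ are supermartingales for every }a\in\Lambda.
\end{equation*}
This is a discrete form of the convexity argument behind the estimates of Bernstein, Evans and Krylov for nonlinear elliptic equations; see \cite{CC}. We also note that a supermartingale with $|Z_{n}|\leq\Gamma$ satisfies
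\begin{equation}\label{qv}
\sum\nolimits_{n}\E(Z_{n+1}-Z_{n})^{2}\leq4\Gamma^{2},
\end{equation}
because each term is at most the increment of $\E(\Gamma-Z_{n})^{2}$.

\begin{lemma}\label{l.bd}
For each $a\in\Lambda$ we have $|\Delta_{a}\varphi(u)+2Q(a)\log N|\leq C\delta^{-C}$, provided $\delta N\geq C$.
\end{lemma}

\begin{proof}
Freeze $N=N(u)$ and put $\tilde{\varphi}=\varphi+Q\log N$. Since $Q(v)=0$, this changes neither the $p_{v}$ nor the supermartingale property.

The number $\tau$ is the volume of the set of increasing fillings of the shape with entries in $[0,1]$. Assigning consecutive intervals to the antidiagonals gives $\tau\geq N^{-Q}$. Dropping the column conditions and using $1/k!\leq e^{N}N^{-k}$ gives $\tau\leq e^{N^{2}}N^{-Q}$. Hence $|\tilde{\varphi}|\leq CN^{2}$ on a ball of radius $\delta N/C$ about $u$. As $p_{v}\leq1$, the function $\tilde{\varphi}$ is concave in each direction $v$. So on the ball $\mathcal{B}$ of half that radius, $|\nabla_{b}\tilde{\varphi}|\leq\Gamma:=CN/\delta$ for $b$ in any fixed finite set. Let $\theta$ be a threshold as in lemma \ref{l.ell}, valid throughout $\mathcal{B}$.

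Let $D=\max(0,-\Delta_{a}\tilde{\varphi})$, and let $\rho$ be the distance to the boundary of $\mathcal{B}$. Let $W$ be the maximum of $\rho D$ on $\mathcal{B}$, attained at $u'$, and put $\rho'=\rho(u')$. We claim that $W\leq C\Gamma/\sqrt{\theta}$. This is clear if $\rho'$ is bounded. Otherwise, start the chain at $u'$, stop it at distance $\rho'/4$, and let $T=\lceil\epsilon\rho'^{2}\rceil$ for a small constant $\epsilon$. The probability that it stops by time $T$ is at most $C\epsilon$. By \eqref{qv} there is $n<T$ such that
\begin{equation*}
\E\Big[\sum_{b}\sum_{v}p_{v}(U_{n})\big(\nabla_{v}\tilde{\varphi}(U_{n}+b)-\nabla_{v}\tilde{\varphi}(U_{n})\big)^{2};\ \text{not stopped}\Big]\leq\frac{C\Gamma^{2}}{T}.
\end{equation*}
The vectors $v$ with $p_{v}(U_{n})\geq\theta$ generate $\Lambda$. So if the finite set of $b$ is large enough, $\Delta_{a}\tilde{\varphi}(U_{n})$ is a bounded linear combination of the differences above with such $v$. The supermartingale inequality now gives
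\begin{equation*}
\frac{W}{\rho'}=D(u')\leq\E D(U_{n})\leq\frac{C\Gamma}{\rho'\sqrt{\epsilon\theta}}+C\epsilon\,\frac{2W}{\rho'}.
\end{equation*}
The claim follows for small $\epsilon$. Thus $\Delta_{a}\tilde{\varphi}\geq-C\delta^{-C}$ near $u$, and (ii) gives the upper bound.
\end{proof}

From now on $N\to\infty$ with $\delta\geq(\log N)^{-8}$, so that $\delta^{-C}=N^{o(1)}$.

\begin{lemma}\label{l.hess}
Every polygon $u$ in the chamber is the polygon of a curve. If $H_{u}\in\mathcal{M}$ is the corresponding form, then for integer $u$ and fixed $a,b\in\Lambda$,
\begin{equation*}
\nabla_{a}\nabla_{b}\varphi(u)=H_{u}(a,b)+O(N^{-1/10}).
\end{equation*}
\end{lemma}

\begin{proof}
Start the chain at $u$ and fix a large integer $j$. For a point $u'$, let $\chi(u')$ be the expected sum of the squared increments of the $\Delta_{a}\varphi$, $a\in\mathcal{V}$, over the first $j$ steps from $u'$. By lemma \ref{l.bd} and \eqref{qv}, there is $n\leq N^{1/2}$ with $\E\chi(U_{n})\leq N^{-1/2+o(1)}$. Outside an event of probability $N^{-1/4+o(1)}$, the point $u'=U_{n}$ therefore satisfies $\chi(u')\leq N^{-1/4}$.

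Fix such a point. Follow a path from it of at most $j$ steps $\pm v$, all with $p_{v}(u')\geq\theta$. By induction on its length, the path has probability at least $(\theta/4d)^{j}=N^{-o(1)}$, and each $\Delta_{a}\varphi$ with $a\in\mathcal{V}$ changes by at most $N^{-1/8+o(1)}$ in each step. The induction closes because the $\log p_{v}$ are among these functions. For large $j$, such paths cover any prescribed bounded neighbourhood of $u'$.

By (i), on that neighbourhood $\varphi$ is within $O(\eta)$ of a quadratic polynomial, where $\eta=N^{-1/9}$. By \eqref{P} and \eqref{S}, its Hessian satisfies \eqref{P0} and \eqref{S0} at $u'$ up to factors $1+O(\eta)$. Parts (a) and (b) of lemma \ref{l.curve} give a form $H'\in\mathcal{M}$, with polygon $u''$, such that
\begin{equation}\label{good}
\Delta_{a}\varphi(u')=H'(a)+O(\eta),\qquad u''=u+O(\eta N).
\end{equation}

Apply this to integer points at bounded distance from $Nu_{0}$, for a fixed $u_{0}$ in the chamber with $N(u_{0})=1$. The forms $H'+2Q\log N$ belong to $\mathcal{M}$ and have polygons $u''/N\to u_{0}$. They are bounded by lemma \ref{l.bd}. Any limit point is a curve with polygon $u_{0}$. This proves the first claim.

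By lemma \ref{l.curve}(c), the $\kappa_{ij}$ are analytic semialgebraic functions on the chamber. By \L ojasiewicz's inequality \cite{BCR}, a continuous semialgebraic function on the slice $N=1$ of the chamber is $O(\delta^{-C})$. Applied to $\kappa_{ij}^{\pm1}$ and their derivatives, this gives $e^{-H_{u}(v)}\leq N^{o(1)}$ and $H'=H_{u''}=H_{u}+O(\eta N^{o(1)})$. So by \eqref{good} and lemma \ref{l.bd},
\begin{equation*}
\Delta_{a}\varphi(u)\geq\E\Delta_{a}\varphi(U_{n})\geq H_{u}(a)-\eta N^{o(1)}
\end{equation*}
for every fixed $a$. Now $\sum_{r}e^{H_{u}(v_{rs})}=w_{s}z'(t_{s})=1$. Comparing with \eqref{E}, we obtain the matching upper bounds for $a=v_{rs}$. Facts (ii) and (i), applied to $\varphi-H_{u}/2$, finish the proof.
\end{proof}

Divide each of the equations \eqref{P0} and \eqref{S0} by its left hand side, and let $\mathcal{A}_{u}$ be the linearization of the resulting system with respect to $H$ at $H_{u}$. By lemma \ref{l.curve}(b), an element of its kernel is tangent to $\mathcal{M}$, and by (c) it vanishes. So $\mathcal{A}_{u}$ is injective. It is semialgebraic and invariant under dilations, so it has a left inverse of norm $O(\delta^{-C})$.

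\subsection{The formal solution}

\begin{lemma}\label{l.formal}
The $F_{g}$ are real analytic on the chamber, and $F_{0}$ has Hessian $H_{u}$. For $n\geq2$ and $2g-2+n>0$, the derivatives of order $n$ of $F_{g}$ are $O(N^{2-2g-n}\delta^{-C})$. The formal series $\exp\sum_{g}F_{g}$ satisfies \eqref{P}, \eqref{S} and \eqref{EE}, with the shifts expanded by Taylor's formula.
\end{lemma}

\begin{proof}
We first work on the dense open set where the critical points of $z$ are simple.

\emph{Derivatives.} For a deformation of $z$, let $V(t)$ be the velocity of $t$ at fixed $z$. Since $w_{i}=|dt/dz^{-\eps_{i}}|$ at $t_{i}$, we have $\dot{t}_{i}=V(t_{i})$ and $\dot{w}_{i}/w_{i}=V'(t_{i})$. So for $a=\sum n_{i}e_{i}$,
\begin{equation}\label{Hdot}
\dot{H}(a)=\sum_{i,j}n_{i}n_{j}\frac{V(t_{i})-V(t_{j})}{t_{i}-t_{j}}=\int_{a}^{2}\dot{\omega}_{0,2},
\end{equation}
where the quotient is $V'(t_{i})$ on the diagonal. By \eqref{var} and the theorem of Eynard and Orantin, $\partial_{b}H_{u}(a)=\int_{b}\int_{a}^{2}\omega_{0,3}$. This tensor is symmetric, so $H_{u}$ is the Hessian of some function $F$. As $H_{ku}=H_{u}-2Q\log k$, the function $F(ku)-k^{2}F(u)+k^{2}Q(u)\log k$ is affine in $u$. Differentiating twice at $k=1$ shows that $F$ differs by an affine function from $\frac12H_{u}(u)+\frac32Q(u)=F_{0}$. We claim that
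\begin{equation}\label{der}
\partial_{a}^{n}F_{g}=\int_{a}^{n}\omega_{g,n}\qquad(n\geq1,\ 2g-2+n>0).
\end{equation}
For $g\neq1$ this follows from the variation formula, together with Euler's identity when $g\geq2$.

\emph{The case $g=1$.} It suffices to take $n=1$. The computation is of the type found in \cite{EKK}. Move $u$ in the direction $a$, choosing the coordinate along the family so that $V=\sum_{c}\mu_{c}/(t-c)$. Then $\dot{z}=O(t^{-3})$ at infinity, so $\sum\eps_{i}t_{i}$ is stationary. Near a critical point $c$ write
\begin{gather*}
\log z=L+\xi^{2}/2,\qquad t=c+k_{1}(\xi+k_{2}\xi^{2}+k_{3}\xi^{3}+\cdots),\\
-x=\sum x_{j}\xi^{j},\qquad\int_{a}\omega_{0,2}=\sum o_{j}\xi^{j}\,d\xi.
\end{gather*}
The derivative at fixed $\xi$ is the derivative at fixed $z$ plus $\dot{L}\xi^{-1}\partial_{\xi}$. Applying it to $x$ and to $t$ gives
\begin{gather*}
\dot{L}=-\frac{o_{0}}{x_{1}},\qquad\dot{x}_{1}=o_{2}+3x_{3}\dot{L},\qquad\mu_{c}=-k_{1}^{2}\dot{L},\\
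\frac{\dot{k}_{1}}{k_{1}}=(4k_{3}-k_{2}^{2})\dot{L}-\sum_{c'\neq c}\frac{\mu_{c'}}{(c-c')^{2}}.
\end{gather*}
Since $z'/z$ is proportional to $\prod(t-c)/\prod(t-t_{i})$, the second logarithmic derivative of $z'/((t-c)z)$ at $c$ is
\begin{equation*}
\sum_{i}\frac{1}{(c-t_{i})^{2}}-\sum_{c'\neq c}\frac{1}{(c-c')^{2}}=\frac{11k_{2}^{2}-8k_{3}}{k_{1}^{2}}.
\end{equation*}
With $x'(c)=-x_{1}/k_{1}$, these formulas yield $\dot{J}/J=\sum_{c}\big(\dot{x}_{1}/x_{1}+12(k_{2}^{2}-k_{3})\dot{L}\big)$. On the other hand, the recursion gives
\begin{equation*}
\int_{a}\omega_{1,1}=-\sum_{c}\Res_{\xi=0}\frac{o_{0}+o_{2}\xi^{2}/3}{2\xi(x_{1}+x_{3}\xi^{2})}\Big(\frac{1}{4\xi^{2}}+k_{3}-k_{2}^{2}\Big)d\xi=-\frac{\dot{J}}{24J}.
\end{equation*}
This proves \eqref{der}.

\emph{The identities.} By \eqref{der}, a shift by $a$ multiplies $\exp\sum F_{g}$ by $e^{\partial_{a}F_{0}}T(a)$, where $T(a)=e^{H_{u}(a)/2}\Theta(a)$. The first factor cancels from all three identities, and
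\begin{equation*}
T(e_{i}-e_{j})=\pm\sqrt{w_{i}w_{j}}\,K(t_{i},t_{j}).
\end{equation*}
Thus \eqref{fay} at four of the points $t_{i}$ is \eqref{P}. The signs are those of its leading order \eqref{P0}.

Next let $p',q'\to t$ in \eqref{fay}, and then let $q\to p$. With $a=[p]-[q]$ we get
\begin{align}
-K(p,t)K(t,q)\,dt&=K(p,q)\sum_{g\geq0,\,n\geq1}\frac{1}{n!}\int_{a}^{n}\omega_{g,n+1}(t,\cdot),\label{dfay}\\
-K(p,t)K(t,p)\,dt\,dp&=\sum_{g\geq0}\omega_{g,2}(t,p).\label{ddfay}
\end{align}
Let $\mathcal{S}_{+}\omega$ be the sum of $w_{r}(\omega/dt)(t_{r})$ over the outer corners, and $\mathcal{S}_{-}\omega$ the same sum over the inner ones. Then $\mathcal{S}_{-}\omega_{0,2}=dx$ and $\mathcal{S}_{+}\omega_{0,2}=-dy$. We apply the variation formula to two trivial deformations, for $n\geq1$ and $(g,n)\neq(0,1)$.

Adding a constant to $Y$ changes $\omega_{0,1}$ by a multiple of $dz$ and changes no other $\omega_{g,n}$. Hence $(\mathcal{S}_{+}+\mathcal{S}_{-})\omega_{g,n+1}=0$. Applying $\mathcal{S}_{+}+\mathcal{S}_{-}$ to \eqref{ddfay} at $p=t_{s}$ gives $\sum_{r}T(v_{rs})T(-v_{rs})=w_{s}z'(t_{s})=1$. This implies \eqref{EE}.

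In the family $(e^{\epsilon}X,e^{-\epsilon}Y)$, the derivative of $\omega_{0,1}$ at fixed $X$ is $dx$. The integrals $\int_{a}^{n}\omega_{g,n}$ with $2g-2+n>0$ are constant, and $H(a)$ has derivative $-2Q(a)$. Take $a=e_{i}-e_{i+1}$, so that $Q(a)=0$. Using \eqref{Hdot} for $(g,n)=(0,2)$, we find that $\mathcal{S}_{-}$ annihilates $\int_{a}^{n}\omega_{g,n+1}$. By the first deformation, so does $\mathcal{S}_{+}$. Now apply to \eqref{dfay} the operator $\mathcal{S}_{\pm}$ of the path opposite to the side from $i$ to $i+1$. Only the term $(g,n)=(0,1)$ of the sum survives, and it equals $\pm(u_{i}-u_{i+1})$. The result is \eqref{S}, with the signs of its leading order \eqref{S0}.

\emph{Regularity.} Let $g\geq1$. The terms of order $2g$ in \eqref{P} and \eqref{S} express $\mathcal{A}_{u}(\operatorname{Hess}F_{g})$ as a polynomial in the derivatives $\partial^{n}F_{g'}$ with $g'<g$, $n\geq2$ and $2g'-2+n>0$. The coefficients are real analytic and semialgebraic. Since $\mathcal{A}_{u}$ is injective, induction shows that $\operatorname{Hess}F_{g}$ extends to a real analytic semialgebraic function on the whole chamber. For $g\geq2$ the same then holds for $F_{g}$, by Euler's identity. The bounds follow from homogeneity and \L ojasiewicz's inequality.
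\end{proof}

\subsection{The expansion up to an affine function}

\begin{lemma}\label{l.aff}
There is an affine function $\ell$, depending only on the chamber, such that for every $M\geq2$
\begin{equation*}
\varphi=\sum_{g=0}^{M}F_{g}+\ell+O(N^{2-2M}),\qquad\text{uniformly for }\delta\geq(\log N)^{-7}.
\end{equation*}
\end{lemma}

\begin{proof}
Put $\psi=\sum_{g\leq M}F_{g}$ and $R=\varphi-\psi$. Let $\nabla^{2}R$ and $\nabla^{3}R$ be the arrays of differences in a basis of $\Lambda$. By lemma \ref{l.hess}, $\nabla^{2}R=O(N^{-1/10})$. Fix $u$, and let $\Sigma$ be the maximum of $|\nabla^{2}R|$ within distance $N^{1/10}$ of $u$.

Divide \eqref{P} and \eqref{S} by their left hand sides, so that they involve only second differences. By lemma \ref{l.formal}, $\psi$ satisfies these equations and \eqref{EE} with error $O(N^{-2M-1})$. Subtracting the first two equations for $\psi$ from those for $\varphi$, and inverting $\mathcal{A}_{u}$, we obtain
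\begin{equation}\label{two}
|\nabla^{2}R(u)|\leq N^{o(1)}\big(\max|\nabla^{3}R|+N^{-1/10}\Sigma+N^{-2M-1}\big).
\end{equation}
The maximum is over a bounded neighbourhood of $u$.

Let $P$ be the transition operator of the following translation invariant walk. It chooses $v$ with probability $e^{H_{u}(v)}/d$, and then moves by $v$, $0$ or $-v$ with probabilities $\frac14,\frac12,\frac14$. Subtracting the two versions of \eqref{EE} gives
\begin{equation*}
(P-1)R=O(N^{-1/10}\Sigma+N^{-2M-1})
\end{equation*}
within distance $N^{1/10}/2$ of $u$. As $P$ commutes with differences, $\nabla^{2}R$ satisfies the same estimate. With $T=\lfloor N^{1/20}\rfloor$ we get, near $u$,
\begin{equation*}
\nabla^{2}R=P^{T}\nabla^{2}R+O(N^{-1/20}\Sigma+N^{-2M-1/2}).
\end{equation*}
Outside an event of negligible probability, each $v$ is chosen at least $TN^{-o(1)}$ times. A symmetric binomial law with $n$ trials is within $O(n^{-1/2})$ of its unit translate in total variation. So the law of the walk at time $T$ is within $T^{-1/2}N^{o(1)}$ of its translate by any $v$. It follows that $|\nabla^{3}R|\leq N^{-1/40+o(1)}\Sigma+O(N^{-2M-1/2})$ near $u$. Then \eqref{two} gives, for large $N$,
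\begin{equation*}
|\nabla^{2}R(u)|\leq N^{-1/50}\Sigma+N^{-2M}.
\end{equation*}
Iterating this $100M$ times yields $\nabla^{2}R=O(N^{-2M})$.

Fix a lattice point $b$ in the chamber and sum along the ray $u+kb$, $k\geq0$, on which $\delta\geq\min(\delta(u),\delta(b))$. The first differences of $R$ converge along the ray, and at $u$ they are within $O(N^{1-2M})$ of their limits. The limits do not depend on $u$, because any two rays stay at bounded distance. Subtracting the corresponding linear function and summing once more proves the estimate. The function $\ell$ does not depend on $M$, since $F_{g}\to0$ along rays for $g\geq2$.
\end{proof}

\subsection{The constant term}

It remains to show that $\ell=0$. We use induction on $d$. Let $G$ be the Barnes function, and put
\begin{equation*}
\gamma(m)=\log G(m+1)-\tfrac12m^{2}\log m+\tfrac34m^{2}-\tfrac12m\log2\pi.
\end{equation*}
Then $\gamma(0)=0$, and $\gamma(m)=\zeta'(-1)-\frac{1}{12}\log m+o(1)$ as $m\to\infty$. For $d=2$ the hook formula gives $\tau=G(\alpha+1)G(\beta+1)/G(\alpha+\beta+1)$, and comparison with \eqref{rect} shows that $\ell=0$.

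Let $d\geq3$, and let $m$ be the gap between the two highest horizontal lines. It is the length of the shorter of the two vertical sides adjacent to the top side. Call the ends of this short side $r$ and $s=r+1$. When $m=0$ these two corners disappear and leave a generic polygon $u^{0}$ with $2d-2$ corners, and the determinant \eqref{tau} equals $\tau(u^{0})$. We mark with a superscript $0$ the quantities attached to $u^{0}$. Fix a point $\bar{u}$ with $m=0$, all other gaps positive, and $N(\bar{u})=1$.

\emph{The curve near $\bar{u}$.} Consider the arc of the curve of $u^{0}$ that corresponds to its top side. On it $z^{0}>0$, the function $y^{0}$ decreases through the coordinate sums of that side, and $x^{0}$ increases from the largest of them to $+\infty$. Let $\chi$ denote $y^{0}$ if $r$ is inner and $x^{0}$ if $r$ is outer. There is a unique $t_{*}$ on the arc with $\chi(t_{*})=u_{r}$. Put
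\begin{equation*}
z=z^{0}+\frac{w}{t_{*}-t},
\end{equation*}
and assign the new pole to the path of $r$. This leaves the function $\chi$ unchanged. We have $t_{r}=t_{*}$ and $w_{r}=w$. Up to factors analytic in $w$ and equal to $1$ at $w=0$,
\begin{equation*}
t_{s}-t_{r}=\frac{w}{z^{0}(t_{*})},\qquad w_{s}=\frac{w}{z^{0}(t_{*})^{2}},\qquad m=\frac{|\chi'(t_{*})|\,w}{z^{0}(t_{*})}.
\end{equation*}
Hence $(z^{0},t_{*},w)$ are analytic coordinates near $\bar{u}$, and by uniqueness $z$ is the curve of $u$ when $m>0$.

Write $n_{i}=\eps_{i}u_{i}$, so that $n_{r}+n_{s}=\pm m$ and
\begin{equation*}
F_{0}=\sum_{i<j}n_{i}n_{j}\log|t_{i}-t_{j}|+\frac12\sum_{i}n_{i}^{2}\log w_{i}+\frac32Q.
\end{equation*}
It follows that $F_{0}-\frac12m^{2}\log m$ is analytic near $\bar{u}$ and equals $F_{0}^{0}$ at $m=0$. As $w\to0$, two critical points of $z$ tend to $t_{*}$, and at them $x'=y'$ tends to $\chi'(t_{*})$. The other critical points tend to those of $z^{0}$. Therefore
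\begin{equation}\label{Jface}
J=m^{2}J^{0}\,(1+o(1))\qquad(m/N\to0).
\end{equation}

\emph{A linear equation in a thin layer.} Let $m_{1}$ be an even integer with $m_{1}\sim N(\log N)^{-6}$. Consider the lattice points within distance $N/\log N$ of $N\bar{u}$ with $0\leq m\leq m_{1}$. Put $\Phi=F_{0}+\gamma(m)$ and $W=\varphi-\Phi$; note that $|W|\leq N^{3}$.

Each $v$ changes $m$ by $0$ or $\pm1$, and the second difference of $\log G(m+1)$ is exactly $\log m$. The fourth derivatives of $F_{0}-\frac12m^{2}\log m$ are $O(N^{-2})$. So $\Delta_{v}\Phi=H_{u}(v)+O(N^{-2})$ for all $m\geq1$. Subtracting from \eqref{EE} we obtain
\begin{equation}\label{lin}
\sum\nolimits_{v}q_{v}\,\Delta_{v}W=O(N^{-2})\qquad(m\geq1),
\end{equation}
where $q_{v}(u)$ lies between $e^{\Delta_{v}\varphi}$ and $e^{\Delta_{v}\Phi}$. In particular $\sum q_{v}\leq3d$.

The vectors $v_{rs'}$ with $s'\neq s$ change $m$, and they satisfy $e^{H_{u}(v_{rs'})}=w_{r}w_{s'}/(t_{r}-t_{s'})^{2}\geq m/CN$. By \eqref{M} we have $mp_{rs}\leq CN(1-p_{rs})$, so $p_{rs'}\geq m/CN$ for one of them. Hence $q_{v}\geq m/CN$ for at least one $v$ that changes $m$.

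\emph{Matching.} Run the chain that jumps by $\pm v$ with probability $q_{v}/6d$ each and otherwise stays put. Start it at a point $u'$ with $m=m_{1}/2$, at distance $O(m_{1})$ from $N\bar{u}$. Stop it when $m=0$, when $m=m_{1}$, or when it leaves the region. Let $T$ be the stopping time and $U$ the final position.

In each step the mean of $\sqrt{m_{1}m}$ decreases by at least $1/CN$. So $\E T\leq CNm_{1}$ from any starting point. The chain is a martingale with bounded steps, so from any point it travels a distance $C\sqrt{Nm_{1}}$ before stopping with probability at most $1/2$. By the strong Markov property, it leaves the region with probability at most $e^{-(\log N)^{2}/C}$, which is negligible. Each of the other two outcomes has probability $\frac12+o(1)$. By \eqref{lin},
\begin{equation}\label{mean}
W(u')=\E W(U)+o(1).
\end{equation}

Let $F_{1}^{0}$ denote the value at $N\bar{u}$. Where $m=0$, the induction hypothesis gives $W=F_{1}^{0}+o(1)$. Where $m\geq m_{1}/2$, lemma \ref{l.aff} and \eqref{Jface} give $W=F_{1}^{0}+\ell+o(1)$. Since $\ell(u')=\E\ell(U)$, equation \eqref{mean} becomes
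\begin{equation*}
\E\big[\ell(U);\ m(U)=0\big]=o(1).
\end{equation*}
Here $U=N\bar{u}+o(N)$, so the linear part of $\ell$ vanishes at $\bar{u}$. As $\bar{u}$ is arbitrary, it vanishes on the hyperplane $m=0$. The same equation then shows that the constant term of $\ell$ is zero.

Rotation by $180$ degrees replaces $(x,y)$ with $(-y,-x)$ and preserves $\tau$, $F_{0}$ and $J$. So $\ell$ also vanishes on the hyperplane where the gap between the two lowest horizontal lines is zero. For $d\geq3$ the two hyperplanes are different, and thus $\ell=0$. Theorem \ref{main} now follows from lemma \ref{l.aff} with $M+1$ in place of $M$. \qed

\end{document}
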